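\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{thmIntro}{Theorem}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\OS}{\Omega_{\mathrm S}}
\newcommand{\OC}{\Omega_{\mathrm C}}
\newcommand{\Ot}{\Omega_{\mathrm{tot}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

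\begin{document}

\title{A Coulomb branch expansion formula for skew-symmetric quantum cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify C\'ordova--Neitzke's generating functions of framed BPS states with canonical basis elements of quantum cluster algebras. For every skew-symmetric quantum cluster algebra, their Coulomb branch prescription gives the Laurent expansion of each quantum cluster monomial in terms of its $g$-vector. It gives the whole triangular basis whenever that basis exists. The main step is a proof of the generalized mutation conjecture of Manschot--Pioline--Sen. As an application, we answer questions of \c{C}anak\c{c}\i--Lampe and C\'ordova--Neitzke on the Kronecker quiver.
\end{abstract}

\maketitle

{\small
\setcounter{tocdepth}{1}
\tableofcontents
}

\section{Introduction}

Fomin--Zelevinsky \cite{FZ} defined cluster algebras, and Berenstein--Zelevinsky \cite{BZ} their quantum deformations, with Lusztig's dual canonical basis in mind. The analogue of that basis for a quantum cluster algebra is the \emph{triangular basis} of Berenstein--Zelevinsky \cite{BZ2} and Qin \cite{Q1}. For quantum unipotent cells it recovers the dual canonical basis \cite{Q2}, and for unpunctured surfaces it is the band basis by recent work of Qin--Shen \cite{QS}.

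A basic problem is to expand these elements in a given cluster. For surfaces, Musiker--Schiffler--Williams \cite{MSW} expand cluster variables as sums over perfect matchings. Quantum versions are due to \c{C}anak\c{c}\i--Lampe \cite{CL} in type $A$ and Kronecker type and to Huang \cite{H} for unpunctured surfaces. Beyond surfaces, there are geometric formulae for quantum cluster variables, see \cite{Ru,E,D}.

A quite different formula has been proposed in physics. The \emph{Coulomb branch formula} of Manschot--Pioline--Sen \cite{MPS1,MPS2,MPS4} attaches Laurent polynomials to a quiver by counting equilibria of charged points on a line. C\'ordova--Neitzke \cite{CN} apply it to a quiver with one extra vertex, and conjecture that the result is the generating function of framed BPS states of a line defect in the sense of \cite{GMN}. They point out the resemblance with canonical bases of cluster algebras and leave the precise relation open. For the Wilson lines $W_n$ of the Kronecker quiver they compute the generating functions $F(W_n)$ for $n\le4$. \c{C}anak\c{c}\i--Lampe observe that these agree with their perfect matching expansions $s_n$, and ask whether this holds for all $n$ \cite[Question A]{CL}. A different prescription, using the Higgs branch, was related to cluster algebras of surfaces by Allegretti \cite{A}. It does not give the Wilson lines \cite{CN}.

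\bigskip

In this article we determine what the prescription of C\'ordova--Neitzke computes. Let $\mathcal A_q$ be a quantum cluster algebra whose $m\times n$ exchange matrix $B$ has skew-symmetric principal part, and let $\{M[a]\mid a\in\bZ^m\}$ be the standard basis of the initial quantum torus. For $g\in\bZ^m$ we add to the quiver a vertex $c$ with $g_i$ arrows $c\to i$ for $1\le i\le n$, where a negative number stands for arrows in the opposite direction. The generating function of C\'ordova--Neitzke is
\[
F(g)=\sum_{\gamma\in\bN^n}\OC(c+\gamma)\,M[g+B\gamma],
\]
where $\OC(c+\gamma)$ is the value of the Coulomb branch formula, see Definition~\ref{Def:F}.

\begin{thmIntro}[Theorem~\ref{Thm:Expansion}]\label{ThmA}
With the notation above, the following statements hold.
\begin{enumerate}
\item A change of the initial seed permutes the series $F(g)$ by the tropical transformation of $g$.
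\item Every quantum cluster monomial of $\mathcal A_q$ is equal to $F(g)$, where $g$ is its $g$-vector.
\item If $\mathcal A_q$ has a triangular basis, then this basis is $\{F(g)\mid g\in\bZ^m\}$.
\end{enumerate}
\end{thmIntro}

The quiver and the seed are arbitrary, and the formula involves no mutation sequence, potential or surface. By part (3) it computes the dual canonical basis of every quantum unipotent cell of symmetric type, and the band basis of every unpunctured surface, in every cluster. For the Kronecker quiver we obtain the following result. It answers the question of \c{C}anak\c{c}\i--Lampe, and also the question of C\'ordova--Neitzke whether the $F(W_n)$ multiply like the irreducible representations of $\mathrm{SU}(2)$.

\begin{thmIntro}[Theorem~\ref{Thm:Kronecker}]
We have $F(W_n)=s_n$ for all $n\in\bN$. Up to a frozen factor in the last term, $F(W_1)F(W_n)=F(W_{n+1})+F(W_{n-1})$ for all $n\ge1$.
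\end{thmIntro}

The input of the Coulomb branch formula is a family of \emph{single-centered invariants} $\OS(\gamma)$. Manschot--Pioline--Sen \cite{MPS3} define a generalized mutation of quivers equipped with such a family. They conjecture that the formula is invariant under it, and check this in examples. Theorem~\ref{ThmA} rests on a proof of their conjecture.

\begin{thmIntro}[Theorem~\ref{Thm:Mutation}, Corollary~\ref{Cor:MPS}]
The Coulomb branch formula is invariant under generalized mutations.
\end{thmIntro}

\bigskip

Our tool is a characterization of the Coulomb branch formula by a congruence of Kazhdan--Lusztig type (Theorem~\ref{Thm:Char}). Its proof uses Reineke's solution of the Harder--Narasimhan recursion \cite{Re} and an integrality theorem of Kontsevich--Soibelman \cite{KS}. It also makes rigorous the physical wall-crossing argument for Coulomb indices, see \cite{MPS2,MPS4}. The idea of controlling spectrum generators and line defects by their leading order in $q$ appears in the physics literature, see Ambrosino--Gaiotto \cite{AG} and Gaiotto \cite{G}.

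We take the Coulomb branch formula as a definition, with the small deformations it requires chosen compatibly as in Section~\ref{Sec:CBF}. We make no claim about its physical derivation, and we do not treat skew-symmetrizable exchange matrices. Outside the cases (2) and (3) of Theorem~\ref{ThmA}, we regard $F(g)$ only as a formal series.

\bigskip

The article is arranged as follows. Section 2 collects the background. Section 3 characterizes the Coulomb branch formula, and Section 4 proves its invariance under generalized mutations. The expansion formula is derived in Section 5, and Section 6 treats the Kronecker quiver.

\section{Background on the Coulomb branch formula and quantum cluster algebras}

\subsection{BPS series}

We write $[a]_+=\max(a,0)$. Let $\Gamma$ be a lattice with basis $e_1,\dots,e_n$ and an integer skew-symmetric form $\la-,-\ra$. Its quiver has $[\la e_i,e_j\ra]_+$ arrows $i\to j$. Let $\Gamma^+$ be the set of non-zero vectors with non-negative coordinates, called \emph{charges}. We denote by $|\gamma|$ the sum of the coordinates of $\gamma$, and by $\le$ the coordinatewise order.

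Let $R$ be a $\lambda$-ring containing $\bQ$, with Adams operations $\psi_1,\psi_2,\dots$. We extend them to $R(y)=R\otimes\bQ(y)\subseteq R(\!(y)\!)$ by $\psi_j(y)=y^j$, and put
\[
v=-y,\qquad \kappa=y^{-1}-y=v-v^{-1}.
\]
An element of $R(y)$ is \emph{symmetric} if it is invariant under $y\mapsto y^{-1}$. We work in the group of series
\[
\bA=1+\sum_{\gamma\in\Gamma^+}\bA_\gamma,\qquad \bA_\gamma\in R(y)x^\gamma,\qquad x^\alpha x^\beta=v^{\la\alpha,\beta\ra}x^{\alpha+\beta}.
\]
A congruence modulo $y^j$ means that all coefficients of the difference lie in $y^jR[[y]]$.

\begin{defn}[Elementary factors, BPS series]
For $\omega\in R(y)$ and $\gamma\in\Gamma^+$ put
\[
\cE(\omega,\gamma)=\exp\Big(\sum_{j\ge1}\tfrac1j\,\psi_j(\omega/\kappa)\,x^{j\gamma}\Big).
\]
Fix a total order on $\Gamma^+$. By induction on $|\gamma|$, every series $\bA$ is uniquely an ordered product $\prod_\gamma\cE(\omega_\gamma,\gamma)$. We call $\bA$ a \emph{BPS series} if all $\omega_\gamma$ are symmetric Laurent polynomials.
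\end{defn}

A power series in commuting variables $s_1,\dots,s_r$ is \emph{admissible} if it is a product of factors $\exp(\sum_j\frac1j\psi_j(\omega_\gamma/\kappa)s^{j\gamma})$, one for each $\gamma\neq0$, with $\omega_\gamma\in R[y^{\pm1}]$.

\begin{theorem}[Kontsevich--Soibelman \cite{KS}, Theorem 9]\label{Thm:KS}
For every symmetric integer matrix $N$, the twist $s^\gamma\mapsto v^{\gamma^TN\gamma}s^\gamma$ preserves admissibility.
\end{theorem}

The statement for general $R$ follows from the one with integer coefficients by the splitting principle. We need the following standard consequence.

\begin{lemma}\label{Lemma:Group}
Being a BPS series does not depend on the total order, and BPS series form a group.
\end{lemma}

\begin{proof}
Choose an integer bilinear form $\chi$ with $\la\alpha,\beta\ra=\chi(\beta,\alpha)-\chi(\alpha,\beta)$. Define the symbol $\sigma$ of a series by $x^\gamma\mapsto v^{-\chi(\gamma,\gamma)}s^\gamma$. The symbol of a product $\bA\bB$ arises from $\sigma(\bA)(s)\,\sigma(\bB)(s')$ by multiplying $s^\alpha s'^\beta$ by $v^{-2\chi(\alpha,\beta)}$ and then setting $s'=s$. By Theorem~\ref{Thm:KS}, series with admissible symbol are closed under products, and they include $\cE(\omega,\gamma)$ for $\omega\in R[y^{\pm1}]$.

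Conversely, suppose that $\sigma(\bA)$ is admissible and that $\omega_\beta\in R[y^{\pm1}]$ for $|\beta|<|\gamma|$. The ordered product of the factors with $|\beta|<|\gamma|$ has admissible symbol and agrees with $\bA$ in degrees less than $|\gamma|$. The difference at $\gamma$ is $\omega_\gamma x^\gamma/\kappa$, so $\omega_\gamma\in R[y^{\pm1}]$. Hence the condition that all $\omega_\gamma$ are Laurent polynomials is independent of the order and is preserved by products. It is also preserved by inverses, since $\cE(\omega,\gamma)^{-1}=\cE(-\omega,\gamma)$.

Let $\iota$ be the anti-automorphism which inverts $y$ and fixes $R$ and all $x^\gamma$. Then $\iota(\bA)^{-1}=\prod\cE(\iota\omega_\gamma,\gamma)$ in the given order. So all $\omega_\gamma$ are symmetric if and only if $\bA$ is fixed by the group automorphism $\bA\mapsto\iota(\bA)^{-1}$.
\end{proof}

Let $\theta\colon\Gamma\to\bR$ be linear. Every series factors uniquely as $\bA=\bA^<\bA^=\bA^>$, where the non-constant terms of the three factors are supported on $\theta<0$, $\theta=0$ and $\theta>0$. For $\theta(\gamma)=0$, Reineke's formula \cite{Re} reads
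\begin{equation}\label{Eqn:Reineke}
\bA^=_\gamma=\sum_{k\ge1}(-1)^{k-1}\sum_{\substack{\gamma_1+\dots+\gamma_k=\gamma\\ \theta(\gamma_1+\dots+\gamma_j)<0\text{ for }j<k}}\bA_{\gamma_1}\cdots\bA_{\gamma_k}.
\end{equation}
Indeed, let $N=\sum_{k\ge0}(-1)^k\sum\bA_{\gamma_1}\cdots\bA_{\gamma_k}$, where now $\theta(\gamma_1+\dots+\gamma_j)<0$ for all $j\le k$. Then $N\bA$ has no terms with $\theta<0$, so $N\bA=\bA^=\bA^>$. Taking the terms with $\theta=0$ gives \eqref{Eqn:Reineke}.

We call $\theta$ \emph{generic for} $\gamma$ if $\theta(\gamma)=0$ and every charge $\beta\le\gamma$ with $\theta(\beta)=0$ is proportional to $\gamma$. To a family $\Omega(\gamma)$ we associate the family $\bar\Omega(\gamma)=\kappa\sum_{j\mid\gamma}\frac1j\psi_j(\Omega(\gamma/j)/\kappa)$, which determines it. For generic $\theta$ we define $\Omega^\theta_\bA(\gamma)$ by
\[
(\log\bA^=)_\gamma=\bar\Omega^\theta_\bA(\gamma)\,x^\gamma/\kappa .
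\]
This is the coefficient $\omega_\gamma$ for any total order which sorts the charges by the sign of $\theta$. So it is a symmetric Laurent polynomial if $\bA$ is a BPS series.

\subsection{The Coulomb branch formula}\label{Sec:CBF}

We follow \cite[Section 2]{MPS4}. Let $\theta$ be generic for $\gamma=\alpha_1+\dots+\alpha_p$. Let $a_{ij}=-a_{ji}$ and $c_i$ be small real deformations of $\la\alpha_i,\alpha_j\ra$ and $\theta(\alpha_i)$ with $\sum c_i=0$. A \emph{word} is a sequence $w=w_1\cdots w_l$ of distinct elements of $\{1,\dots,p\}$. We put
\[
J(w)=\sum_{r<s}a_{w_rw_s},\qquad J_0(w)=\sum_{r<s}\la\alpha_{w_r},\alpha_{w_s}\ra,\qquad c(w)=\sum_rc_{w_r}.
\]
The deformation must be so small that it changes no non-zero sign of these sums. It must also satisfy $J(w)\neq0$ for $l\ge2$ and $c(w)\ne0$ for $0<l<p$.

We choose the $a_{ij}$ once for each multiset of charges, and \emph{compatibly}: after deleting some charges, the signs of $J$ are those chosen for the smaller multiset, up to renumbering equal charges. For example, list the charges according to a fixed total order on $\Gamma^+$, and add $\epsilon_{ij}>0$ to $\la\alpha_i,\alpha_j\ra$ for $i<j$, with $\epsilon_{12}\gg\epsilon_{13}\gg\dots\gg\epsilon_{23}\gg\cdots$. This also works after a preliminary deformation of the form itself, as in \cite[Section 2.5]{MPS4}. We shall see that the final formula does not depend on these choices.

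\begin{defn}[Coulomb index]
For a word $w$ of length $p$, let $D(w)$ be the number of critical points of
\[
V(z)=-\sum_{i<j}a_{ij}\operatorname{sign}(z_j-z_i)\log|z_j-z_i|-\sum_ic_iz_i
\]
in the region $z_{w_1}<\dots<z_{w_p}$ modulo translation, counted with the sign of the Hessian. Degenerate critical points are counted by topological degree. The \emph{Coulomb index} is
\[
g_{\mathrm C}(\alpha_1,\dots,\alpha_p)=\kappa^{1-p}\sum_wD(w)\,v^{J_0(w)}.
\]
\end{defn}

Since $V(-z)=-V(z)$, reversing $w$ multiplies $D(w)$ by $(-1)^{p-1}$. It also negates $J_0(w)$, so $g_{\mathrm C}$ is symmetric.

\begin{defn}[Coulomb branch formula]\label{Def:CBF}
Let $R_{\mathrm u}$ be the polynomial ring over $\bQ$ in the independent symbols $\psi_j\OS(\beta)$, where $j\ge1$ and $\beta\in\Gamma^+$. Put $\Ot(\alpha)=\OS(\alpha)+H(\alpha)$ and
\begin{equation}\label{Eqn:CBF}
\bar\Omega_{\mathrm C}^\theta(\gamma)=\sum_{p\ge1}\frac1{p!}\sum_{\alpha_1+\dots+\alpha_p=\gamma}g_{\mathrm C}(\alpha_1,\dots,\alpha_p)\prod_{i=1}^p\bar\Omega_{\mathrm{tot}}(\alpha_i).
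\end{equation}
Here $H(\gamma)\in R_{\mathrm u}(y)$ is fixed recursively by the \emph{minimal modification hypothesis}: it is symmetric, it vanishes at $y=\infty$, and it makes $\OC^\theta(\gamma)$ a Laurent polynomial. For given \emph{single-centered invariants} $\OS\colon\Gamma^+\to R$ we evaluate $\OC^\theta(\gamma)$ through the resulting map $R_{\mathrm u}\to R$.
\end{defn}

Single-centered invariants $\OS(\beta;y,t)\in\bQ[y^{\pm1},t^{\pm1}]$ are also allowed. One then substitutes $\OS(\beta;y^j,t^j)$ for $\psi_j\OS(\beta)$ after $H$ has been determined. The \emph{trivial} invariants are given by $\OS(e_i)=1$ and $\OS(\beta)=0$ otherwise.

\subsection{Quantum cluster algebras}\label{Sec:QCA}

Let $(B,\Lambda)$ be a compatible pair \cite{BZ} with $B^T\Lambda=(dI\ \ 0)$ for a positive integer $d$. The quantum torus has basis $M[a]$, $a\in\bZ^m$, with $M[a]M[b]=q^{a^T\Lambda b/2}M[a+b]$. Let $f_1,\dots,f_m$ be the standard basis of $\bZ^m$ and let $e_1,\dots,e_n$ be the columns of $B$. We put
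\[
x^a=M[a],\qquad v=q^{-d/2},\qquad\la a,b\ra=-a^T\Lambda b/d .
\]
Then $x^ax^b=v^{\la a,b\ra}x^{a+b}$ and $\la a,e_i\ra=a_i$. The $e_i$ form a basis of a lattice $\Gamma$ as above.

We use the description of mutation at $k$ by the quantum dilogarithm \cite{FG,Ke}. Put $f_k'=-f_k+\sum_i[-b_{ik}]_+f_i$ and $f_i'=f_i$ for $i\ne k$. In this basis the mutated pair is given by the same form and by the vectors
\[
e_k'=-e_k,\qquad e_j'=e_j+[\la e_j,e_k\ra]_+e_k\quad(j\ne k),
\]
see \cite[Section 3]{BZ}. So we may identify the two quantum tori. Let $\bE=\cE(1,e_k)=\prod_{i\ge0}(1+v^{2i+1}x^{e_k})^{-1}$. Then $\bE x^{f_k'}\bE^{-1}=x^{f_k'}+x^{f_k'+e_k}$ is the new quantum cluster variable, and $\bE$ commutes with the other $x^{f_i}$. Hence the expansions $U$ and $U'$ of an element of $\mathcal A_q$ in the two seeds satisfy
\begin{equation}\label{Eqn:ClusterMutation}
U=\bE\,U'\,\bE^{-1}.
\end{equation}

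A series $U=x^g+\sum_{\gamma\in\Gamma^+}U_\gamma x^{g+\gamma}$ with $U_\gamma\in\bQ[q^{\pm1/2}]$ is \emph{pointed at} $g$. It is \emph{bar-invariant} if all $U_\gamma$ are invariant under $q^{1/2}\mapsto q^{-1/2}$. The normalized product is $[x^bU]=v^{-\la b,g\ra}x^bU$. We allow negative powers of frozen variables in quantum cluster monomials. Every quantum cluster monomial is pointed at its (extended) $g$-vector \cite{T}.

\begin{defn}[Triangular basis, Qin \cite{Q1}]\label{Def:Triangular}
Suppose that some seed has quantum cluster variables whose $g$-vectors agree with $-f_1,\dots,-f_n$ in the first $n$ coordinates. We call it the \emph{injective seed}. A \emph{triangular basis} is a basis of bar-invariant elements $L_g$ pointed at $g\in\bZ^m$ which contains the quantum cluster monomials of the initial and injective seeds and satisfies, for all $g$ and $i\le n$,
\[
[x^{f_i}L_g]\in L_{g+f_i}+\sum_{\gamma\in\Gamma^+}q^{-1/2}\bZ[q^{-1/2}]\,L_{g+f_i+\gamma}.
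\]
\end{defn}

\section{A characterization of the Coulomb branch formula}

\subsection{The Coulomb series}

This section is devoted to the following theorem, whose proof is completed in Section~\ref{Sec:ProofChar}.

\begin{theorem}\label{Thm:Char}
For every $\OS\colon\Gamma^+\to R$ there is a unique BPS series $\bA$ with
\begin{equation}\label{Eqn:Congruence}
\bA\equiv1+y\sum_{\gamma\in\Gamma^+}\OS(\gamma)x^\gamma\pmod{y^2}.
\end{equation}
The functions $H$ of Definition~\ref{Def:CBF} exist and do not depend on $\theta$, and $\OC^\theta(\gamma)=\Omega^\theta_\bA(\gamma)$ whenever $\theta$ is generic for $\gamma$.
\end{theorem}

We call $\bA$ the \emph{Coulomb series} of $\OS$. It does not involve any deformation parameters.

\subsection{Coulomb indices via bracketings}

\begin{defn}[Bracketing numbers]
Put $A(w)=1$ for words of length one. For longer words put $A(w)=0$ if $J(w)<0$, and
\[
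A(w)=\sum_{k\ge2}(-1)^k\sum_{w=w^1\cdots w^k}A(w^1)\cdots A(w^k)\qquad\text{if }J(w)>0,
\]
where the inner sum runs over all ways to cut $w$ into $k$ non-empty pieces.
\end{defn}

Thus $A(w)$ is a signed count of the bracketings of $w$ in which every bracket encloses a word with $J>0$. Other combinatorial descriptions of Coulomb indices are given in \cite{MPS2,AP}.

\begin{prop}\label{Prop:Bracket}
We have
\begin{equation}\label{Eqn:Bracket}
D(w)=\sum_{k\ge1}(-1)^{k-1}\sum_{\substack{w=w^1\cdots w^k\\ c(w^1\cdots w^j)<0\text{ for }j<k}}A(w^1)\cdots A(w^k).
\end{equation}
\end{prop}

\begin{proof}
We may assume that $w=12\cdots p$. Put $u_k=1/(z_{k+1}-z_k)$ and $C_k=c_1+\dots+c_k$ for $1\le k<p$, and
\[
\Phi_k(u)=\sum_{i\le k<j}\frac{a_{ij}}{u_i^{-1}+\dots+u_{j-1}^{-1}}.
\]
The derivative of $V$ with respect to the $k$-th gap $1/u_k$ is $C_k-\Phi_k$. So the critical points are the solutions of $\Phi(u)=C$, and the Hessian has the sign of the Jacobian of $\Phi$.

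The map $\Phi$ extends continuously to $\bR_{\ge0}^{p-1}$ and is positively homogeneous of degree one. On the face $u_k=0$ we have $\Phi_k=0$, and the other components are those of the maps $\Phi'$ and $\Phi''$ attached to $w'=1\cdots k$ and $w''=(k+1)\cdots p$. If $u_r,\dots,u_{s-1}$ is a maximal run of positive coordinates, then
\begin{equation}\label{Eqn:Virial}
\sum_{r\le k<s}\Phi_k(u)/u_k=J(r\,(r+1)\cdots s)\ne0 .
\end{equation}
So $\Phi$ vanishes only at $0$, and hence it is proper. It maps the boundary into the coordinate hyperplanes. Therefore its degree over $C$ depends only on the sign vector $\varepsilon$ of $C$. We denote this degree by $D(w;\varepsilon)$.

Fix $k$, and let $\varepsilon'$ and $\varepsilon''$ be the parts of $\varepsilon$ before and after position $k$. Extend $\Phi$ to $u_k\le0$ as $\Phi'\times\operatorname{id}\times\Phi''$. The extension is continuous and proper, and it maps the boundary of its domain into the hyperplanes $C_j=0$ with $j\ne k$. So its degree does not depend on the sign of $C_k$. Computing it on both sides gives
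\[
D(w;\varepsilon',+,\varepsilon'')=D(w;\varepsilon',-,\varepsilon'')+D(w';\varepsilon')\,D(w'';\varepsilon'').
\]
Put $A^*(w)=D(w;+,\dots,+)$. By induction on the length and on the number of minus signs, this relation yields \eqref{Eqn:Bracket} with $A^*$ in place of $A$, for every sign vector.

Finally, \eqref{Eqn:Virial} shows that $\sum_kC_k/u_k=J(w)$ at every solution. If $J(w)<0$, this forces $A^*(w)=0$. If $J(w)>0$, it forces $D(w;-,\dots,-)=0$, which by \eqref{Eqn:Bracket} is the recursion defining $A$. Hence $A^*=A$.
\end{proof}

\subsection{Proof of the characterization}\label{Sec:ProofChar}

Let $\Ot(\alpha)\in R(y)$ be arbitrary for the moment, and put $\xi_\alpha=\bar\Omega_{\mathrm{tot}}(\alpha)x^\alpha/\kappa$. For charges $\alpha_1,\dots,\alpha_p$ and a word $w$ of length $l$ put $\xi_w=\xi_{\alpha_{w_1}}\cdots\xi_{\alpha_{w_l}}$. For a non-empty set $S\subseteq\{1,\dots,p\}$ let $A[S]=\sum_wA(w)\xi_w$, summed over the orderings $w$ of $S$. Since the deformations are compatible, $A[S]$ depends only on the multiset of charges indexed by $S$. Define
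\begin{equation}\label{Eqn:Series}
\bA=1+\sum_{p\ge1}\frac1{p!}\sum_{\alpha_1,\dots,\alpha_p\in\Gamma^+}A[\{1,\dots,p\}].
\end{equation}

\begin{lemma}\label{Lemma:Series}
The right-hand side of \eqref{Eqn:CBF} is equal to $\bar\Omega^\theta_\bA(\gamma)$.
\end{lemma}

\begin{proof}
After multiplication by $x^\gamma/\kappa$, the term of \eqref{Eqn:CBF} indexed by $(\alpha_1,\dots,\alpha_p)$ becomes $\frac1{p!}\sum_wD(w)\xi_w$. By Proposition~\ref{Prop:Bracket},
\[
\sum_wD(w)\xi_w=\sum(-1)^{k-1}A[S_1]\cdots A[S_k],
\]
summed over the ordered set partitions $(S_1,\dots,S_k)$ of $\{1,\dots,p\}$ with $c(S_1\cup\dots\cup S_j)<0$ for $j<k$. The undeformed partial sums are then at most zero. Cut the partition at the places where they vanish. This gives a coarser ordered partition $(T_1,\dots,T_l)$ into sets whose total charges are proportional to $\gamma$.

For such a set $T$ let $A^=[T]=\sum(-1)^{k-1}A[S_1]\cdots A[S_k]$, summed over the ordered partitions of $T$ all of whose proper undeformed partial sums are negative. Then
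\[
\sum_wD(w)\xi_w=\sum_{l\ge1}(-1)^{l-1}\sum_{\substack{(T_1,\dots,T_l)\\ c(T_1\cup\dots\cup T_j)<0\text{ for }j<l}}A^=[T_1]\cdots A^=[T_l].
\]
The elements $A^=[T_j]$ commute. No proper non-empty subset has $c=0$, so exactly one cyclic rotation of any $(T_1,\dots,T_l)$ satisfies the condition on $c$. We may therefore drop that condition and insert a factor $1/l$.

Now sum over $p$ and $(\alpha_1,\dots,\alpha_p)$ with weight $1/p!$. By the product rule for exponential generating functions and \eqref{Eqn:Reineke}, the $A^=[T]$ assemble to the components of $\bA^=$. The total is the component at $\gamma$ of $\sum_l(-1)^{l-1}(\bA^=-1)^l/l=\log\bA^=$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Char}]
Suppose that two BPS series satisfy \eqref{Eqn:Congruence} and agree in degrees less than $|\gamma|$. Then their coefficients $\omega_\gamma$ differ by a symmetric Laurent polynomial in $yR[[y]]$, which must be zero. This proves uniqueness.

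For existence we may take $R=R_{\mathrm u}$. Suppose that $H(\beta)$ has been chosen for $|\beta|<N$, and that the series \eqref{Eqn:Series} agrees with a BPS series $\bA'$ in degrees less than $N$. Let $|\gamma|=N$. By Lemma~\ref{Lemma:Series},
\[
\big(\OC^\theta(\gamma)-\Omega^\theta_{\bA'}(\gamma)\big)x^\gamma=\kappa\,(\bA_\gamma-\bA'_\gamma).
\]
The right-hand side does not depend on $\theta$, and $\Omega^\theta_{\bA'}(\gamma)$ is a symmetric Laurent polynomial by Lemma~\ref{Lemma:Group}. Moreover, $\OC^\theta(\gamma)$ is the sum of $H(\gamma)$ and a known symmetric element. A symmetric rational function is a rational function of $y+y^{-1}$. So it is uniquely the sum of a symmetric Laurent polynomial and a symmetric function vanishing at $0$ and $\infty$. Hence $H(\gamma)$ exists, is unique and is independent of $\theta$. The displayed equation then shows that $\bA$ agrees with a BPS series in degrees up to $N$. By induction $\bA$ is a BPS series, and $\OC^\theta(\gamma)=\Omega^\theta_\bA(\gamma)$.

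It remains to check \eqref{Eqn:Congruence}. Since $H$ vanishes at $y=0$, we have $\xi_\alpha\equiv y\,\OS(\alpha)x^\alpha\pmod{y^2}$. If $w$ has length $p\ge2$ and $A(w)\ne0$, then $J(w)>0$ and so $J_0(w)\ge0$. The coefficient of $\xi_w$ is divisible by $y^{p+J_0(w)}$, hence by $y^2$.
\end{proof}

\begin{rem}
In \cite{MPS4} the monomials with at most two factors $\psi_j\OS(\beta)$ are omitted from $H$ at the outset. This agrees with Definition~\ref{Def:CBF}. Indeed, let $\la\beta_1,\beta_2\ra\ge0$. In the monomials with at most two factors that involve only $\beta_1$ and $\beta_2$, the series \eqref{Eqn:Series} with $H=0$ agrees with the BPS series $\cE(\OS(\beta_1),\beta_1)\,\cE(\OS(\beta_2),\beta_2)$.
\end{rem}

\section{Generalized mutations}

\subsection{The setup}

Fix a vertex $k$. Let $\ell_1,\dots,\ell_r$ be positive integers, and let $t_1,\dots,t_r$ be units of $R$ with $\psi_i(t_j)=t_j^i$. We put
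\[
\mu=\sum_j\ell_j^2,\qquad\tau=\prod_jt_j^{\ell_j},\qquad\varphi(\alpha)=\alpha+\mu\,[\la\alpha,e_k\ra]_+\,e_k .
\]
The mutated basis consists of $e_k'=-e_k$ and $e_j'=\varphi(e_j)$ for $j\ne k$. Let $\Gamma'^+$ be its set of charges. The semigroup $C=\Gamma^+\cap\Gamma'^+$ contains no multiple of $e_k$ and meets every coset of $\bZ e_k$ in a finite interval. Put
\[
P=\{\alpha\in\Gamma^+\setminus\bZ e_k\mid\varphi(\alpha)\in\Gamma'^+\}=\{\alpha\in C\mid\varphi(\alpha)\in C\}.
\]

\begin{defn}[Generalized mutation]\label{Def:Mutation}
Single-centered invariants $\OS$ are \emph{mutable at} $k$ if $\OS(\ell e_k)=\sum_{\ell_j=\ell}t_j$ for all $\ell\geq1$, and $\OS$ vanishes on all other charges outside $P$. The mutated invariants are
\[
\OS'(\ell e_k')=\sum_{\ell_j=\ell}t_j^{-1},\qquad\OS'(\varphi(\alpha))=\tau^{[\la\alpha,e_k\ra]_+}\,\OS(\alpha)\quad(\alpha\in P),
\]
and zero on the rest of $\Gamma'^+$.
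\end{defn}

We put $\bE=\prod_j\cE(t_j,\ell_je_k)$ and $\bE'=\prod_j\cE(t_j^{-1},\ell_je_k')$. Ordinary mutation is the case $r=\ell_1=t_1=1$.

\begin{theorem}\label{Thm:Mutation}
Let $\bA$ and $\bA'$ be the Coulomb series of $\OS$ and $\OS'$. There is a series $\bB$ with non-constant terms supported on $C$ such that
\[
\bA=\bE\,\bB,\qquad\bA'=\bB\,\bE'.
\]
In particular, if $\theta(e_k)<0$, then $\bA^<=\bE\,\bA'^<$ and $\bA^==\bA'^=$.
\end{theorem}

\subsection{A basis adapted to both seeds}

Put $z=x^{e_k}$. Let $\mathcal U$ be the algebra of finite sums $f=\sum_{\alpha\in\Gamma}f_\alpha x^\alpha$ over $R(y)$ for which $\bE f\bE^{-1}$ is again a finite sum. For $\alpha\in\Gamma$ and $h=\la\alpha,e_k\ra$ we define
\[
u_\alpha=\begin{cases}x^\alpha&\text{if }h\le0,\\ \bE^{-1}x^\alpha\,\bE&\text{if }h\ge0.\end{cases}
\]

\begin{lemma}\label{Lemma:Basis}
\begin{itemize}
\item[(a)] If $h\ge0$, then $u_\alpha=\tau^h\,\bE'x^{\varphi(\alpha)}\bE'^{-1}$.
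\item[(b)] The $u_\alpha$ form a basis of $\mathcal U$. Those with $\alpha\in P$ form a basis of the space of elements of $\mathcal U$ supported on $C$.
\item[(c)] We have $\bE u_\alpha\equiv x^\alpha$ and $u_\alpha\bE'\equiv\tau^{[h]_+}x^{\varphi(\alpha)}$ modulo $y$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\bE=\prod_j\prod_{i\ge1}(1-y^{2i-1}t_jz^{\ell_j})^{-1}$ and $x^\alpha z=y^{2h}zx^\alpha$. For $h\ge0$ this gives
\[
u_\alpha=\prod_j\prod_{i=1}^{\ell_jh}\big(1-y^{2i-1}t_jz^{\ell_j}\big)\,x^\alpha,\qquad
\bE'x^{\varphi(\alpha)}\bE'^{-1}=\prod_j\prod_{i=1}^{\ell_jh}\big(1-y^{1-2i}t_j^{-1}z^{-\ell_j}\big)\,x^{\varphi(\alpha)}.
\]
The term of $u_\alpha$ of highest degree in $z$ is $(-1)^{\sum\ell_jh}y^{\mu h^2}\tau^hz^{\mu h}x^\alpha$. This equals $\tau^hx^{\varphi(\alpha)}$, because $z^{\mu h}x^\alpha=v^{-\mu h^2}x^{\varphi(\alpha)}$ and $\sum\ell_jh\equiv\mu h^2\pmod 2$. Factoring it out proves (a).

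We prove (b) for one coset of $\bZ e_k$ at a time. The number $h$ is constant on the coset. If $h\le0$, the same computation shows that $\bE x^\alpha\bE^{-1}$ is a finite sum, so every $x^\alpha$ lies in $\mathcal U$. If $h\ge0$, then $\bE f\bE^{-1}$ is a finite sum exactly when $f$ is a finite combination of the $u_\alpha$. The extreme terms of $u_\alpha$ are $x^\alpha$ and a unit times $x^{\varphi(\alpha)}$. Considering the least and the greatest $\alpha$ that occur in a combination gives the second assertion.

For (c), if $h\ge0$ the two products are $x^\alpha\bE$ and $\tau^h\bE'x^{\varphi(\alpha)}$. If $h\le0$ they are $\bE x^\alpha$ and $x^\alpha\bE'$. In all four cases, multiplying the monomial with $z^{\pm N}$ produces the factor $v^{N|h|}$. Since $\bE\equiv\bE'\equiv1\pmod y$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Mutation}]
For $\alpha\in P$ and a symmetric Laurent polynomial $\omega$ put
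\[
\cE_\alpha(\omega)=\exp\Big(\sum_{j\ge1}\tfrac1j\,\psi_j(\omega/\kappa)\,u_\alpha^j\Big).
\]
If $h\le0$, this is $\cE(\omega,\alpha)$. If $h\ge0$, then Lemma~\ref{Lemma:Basis}(a) gives
\[
\cE_\alpha(\omega)=\bE^{-1}\cE(\omega,\alpha)\,\bE=\bE'\,\cE(\tau^h\omega,\varphi(\alpha))\,\bE'^{-1}.
\]
By Lemma~\ref{Lemma:Group}, $\cE_\alpha(\omega)$ is thus a BPS series for both bases of $\Gamma$.

Let $\deg\alpha$ be the sum of the coordinates of $\alpha$ other than the $k$-th. It is the same for both bases, it is positive on $P$, and $P$ has finitely many elements of each degree. Consider a product
\[
\bB=\prod_{\alpha\in P}\cE_\alpha(\omega_\alpha),
\]
ordered by degree. By Lemma~\ref{Lemma:Basis}(b) we can write $\bB=1+\sum_{\alpha\in P}b_\alpha u_\alpha$. Here $b_\alpha=\omega_\alpha/\kappa+r_\alpha$, where $r_\alpha\in R(y)$ depends only on the $\omega_\beta$ with $\deg\beta<\deg\alpha$. Choose $\omega_\alpha$ inductively as the symmetric Laurent polynomial with $\omega_\alpha\equiv\OS(\alpha)-\kappa r_\alpha\pmod y$. Then
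\[
b_\alpha\equiv y\,\OS(\alpha)\pmod{y^2}.
\]
Now $\bE\bB=\bE+\sum b_\alpha\bE u_\alpha$ is a BPS series for $\Gamma^+$, and $\bE\equiv1+y\sum_jt_jz^{\ell_j}\pmod{y^2}$. By Lemma~\ref{Lemma:Basis}(c), $\bE\bB$ satisfies \eqref{Eqn:Congruence} for $\OS$. In the same way $\bB\bE'$ is a BPS series for $\Gamma'^+$ which satisfies \eqref{Eqn:Congruence} for $\OS'$. By the uniqueness in Theorem~\ref{Thm:Char}, these series are $\bA$ and $\bA'$.

If $\theta(e_k)<0$, their factorizations are $\bA=(\bE\bB^<)\,\bB^=\,\bB^>$ and $\bA'=\bB^<\,\bB^=\,(\bB^>\bE')$. This gives the last assertion.
\end{proof}

\subsection{The conjecture of Manschot--Pioline--Sen}

The next statement is the conjecture of \cite[Section 1.2]{MPS3}, where $\mu$ is denoted by $M$. We set $\OC^\theta(\gamma)=0$ if $\gamma$ is not a charge for the basis under consideration.

\begin{cor}\label{Cor:MPS}
Let $\OS$ take values in $\bQ[y^{\pm1},t^{\pm1}]$, and write $\OS(\ell e_k)=\sum_{a,b}\Omega_{a,b}(\ell)\,y^at^b$. Assume that the $\Omega_{a,b}(\ell)=\Omega_{-a,-b}(\ell)$ are non-negative integers, almost all zero, and put $\mu=\sum\ell^2\,\Omega_{a,b}(\ell)$. Assume that $\OS$ vanishes outside $P\cup\bN e_k$, and define
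\[
\OS'(\ell e_k')=\OS(\ell e_k),\qquad\OS'(\varphi(\alpha))=\OS(\alpha)\quad(\alpha\in P),
\]
and $\OS'=0$ elsewhere. Then $\OC^\theta(\gamma)=\OC'^{\,\theta}(\gamma)$ for all $\gamma\notin\bZ e_k$ and all generic $\theta$ with $\theta(e_k)<0$. Moreover, $\OC(\ell e_k)=\OC'(\ell e_k')$.
\end{cor}

\begin{proof}
Introduce a variable $t_j$ for each monomial $y^at^b$ of each $\OS(\ell e_k)$, counted with multiplicity, and put $\ell_j=\ell$. Let $R$ be the polynomial ring over $\bQ[t_1^{\pm1},\dots,t_r^{\pm1}]$ in the symbols $\psi_i\OS(\alpha)$ with $\alpha\in P$. Theorems~\ref{Thm:Char} and~\ref{Thm:Mutation} give $\OC^\theta(\gamma)=\OC'^{\,\theta}(\gamma)$ in $R[y^{\pm1}]$, for the mutated invariants of Definition~\ref{Def:Mutation}. Both sides vanish unless $\gamma\in C$.

Now send each $t_j$ to its monomial and each $\psi_i\OS(\alpha)$ to $\OS(\alpha;y^i,t^i)$. Since $\Omega_{a,b}(\ell)=\Omega_{-a,-b}(\ell)$, this sends $\tau$ to $1$ and $\sum_{\ell_j=\ell}t_j^{-i}$ to $\OS(\ell e_k;y^i,t^i)$. So the mutated invariants become those in the statement.

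Finally, the parts of $\bA$ and $\bA'$ supported on $\bZ e_k$ are $\bE$ and $\bE'$. Hence $\OC(\ell e_k)$ and $\OC'(\ell e_k')$ are both equal to $\OS(\ell e_k)$.
\end{proof}

\begin{defn}[Mutable invariants]
Integer-valued single-centered invariants with $\OS(\ell e_i)=\delta_{\ell,1}$ for all $i$ are \emph{mutable} if every finite sequence of ordinary mutations can be applied to them.
\end{defn}

The trivial invariants are mutable, since they mutate to trivial invariants. For the quivers most relevant to C\'ordova--Neitzke there is no other choice.

\begin{cor}\label{Cor:Green}
Suppose that a sequence of ordinary mutations at basis vectors $\beta_1,\dots,\beta_N\in\Gamma^+$ leads to the basis $\{-e_1,\dots,-e_n\}$, that is, it is a maximal green sequence \cite{Ke}. Then the trivial invariants are the only mutable ones, and their Coulomb series is $\cE(1,\beta_1)\cdots\cE(1,\beta_N)$.
\end{cor}

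\begin{proof}
Let $\OS$ be mutable, let $\bA_{(s)}$ be the Coulomb series after $s$ mutations, and let $\theta(\gamma)=-|\gamma|$. Theorem~\ref{Thm:Mutation} gives $\bA_{(s-1)}^<=\cE(1,\beta_s)\,\bA_{(s)}^<$. Since $\bA_{(0)}^<=\bA_{(0)}$ and $\bA_{(N)}^<=1$, the series $\bA_{(0)}$ is the stated product. It determines $\OS$ by \eqref{Eqn:Congruence}.
\end{proof}

\section{An expansion formula for skew-symmetric quantum cluster algebras}

\subsection{Framed generating functions}

We use the notation of Section~\ref{Sec:QCA}. Fix mutable single-centered invariants on $\Gamma$, for instance the trivial ones, and let $\bA$ be their Coulomb series. For $g\in\bZ^m$ we extend $\Gamma$ to $\widehat\Gamma=\Gamma\oplus\bZ c$ by $\la c,e_i\ra=g_i$. We put $\OS(c)=1$, and $\OS=0$ on all other charges involving $c$.

\begin{defn}[Framed generating function, C\'ordova--Neitzke \cite{CN}]\label{Def:F}
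For $\gamma\in\Gamma^+\cup\{0\}$ choose $\theta$ with $\theta(e_i)>0$ for all $i$ and $\theta(c+\gamma)=0$. Such a $\theta$ is generic for $c+\gamma$, and we write $\OC(c+\gamma)=\OC^\theta(c+\gamma)$. We put
\[
F(g)=\sum_{\gamma\in\Gamma^+\cup\{0\}}\OC(c+\gamma)\,x^{g+\gamma}.
\]
\end{defn}

The spin variable of \cite{CN} is our $v$. Changing the signs of both $\theta$ and the form does not affect the Coulomb branch formula.

\begin{theorem}\label{Thm:Expansion}
\begin{itemize}
\item[(a)] Let $F'$ denote the framed generating functions of the seed and the invariants mutated at $k$. Then $F(g)=\bE\,F'(g+[g_k]_+e_k)\,\bE^{-1}$, where $\bE=\cE(1,e_k)$.
\item[(b)] Every quantum cluster monomial is equal to $F(g)$, where $g$ is its $g$-vector.
\item[(c)] If $(L_g)$ is a triangular basis, then $L_g=F(g)$ for all $g\in\bZ^m$.
\end{itemize}
\end{theorem}

We first characterize $F(g)$. From now on we expand coefficients in $\bQ(\!(q^{-1/2})\!)$, and $\equiv$ denotes congruence modulo $q^{-1/2}$. Let $\widehat\bA$ be the Coulomb series on $\widehat\Gamma$. Its part of degree zero in $c$ is $\bA$. We denote its part of degree one by $\widehat\bA_1$, and identify $x^{c+\gamma}$ with $x^{g+\gamma}$.

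\begin{prop}\label{Prop:F}
We have $F(g)=\kappa\,\widehat\bA_1\bA^{-1}$. This is the unique bar-invariant series pointed at $g$ with
\[
F(g)\,\bA\equiv x^g .
\]
\end{prop}

\begin{proof}
Fix $\gamma$ and $\theta$ as in Definition~\ref{Def:F}, and discard all charges which are not at most $c+\gamma$. The remaining charges have $\theta>0$ if they do not involve $c$, and $\theta<0$ if they involve $c$ and differ from $c+\gamma$. Hence $\widehat\bA^>=\bA$, and the coefficient of $x^{c+\gamma}$ in $\widehat\bA\bA^{-1}=\widehat\bA^<\widehat\bA^=$ is its coefficient in $\widehat\bA^=$. By Theorem~\ref{Thm:Char} this is $\OC(c+\gamma)/\kappa$, which proves the formula and the bar-invariance.

The congruence \eqref{Eqn:Congruence} gives $\widehat\bA_1\equiv yx^g\pmod{y^2}$, so $F(g)\bA\equiv x^g$. If two series with the stated properties first differ at $x^{g+\gamma}$, then the difference of their coefficients there is bar-invariant and lies in $q^{-1/2}\bQ[q^{-1/2}]$. So it is zero.
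\end{proof}

\begin{lemma}\label{Lemma:Product}
Let $b\in\bZ^m$ satisfy $b_i\ge0$ for $i\le n$. Then $F(b)=x^b$, and $[x^bF(g)]\,\bA\equiv x^{b+g}$ for all $g$.
\end{lemma}

\begin{proof}
Left multiplication by $v^{-\la b,g\ra}x^b$ sends $x^{g+\gamma}$ to $v^{\la b,\gamma\ra}x^{b+g+\gamma}$, and $\la b,\gamma\ra\ge0$ for $\gamma\in\Gamma^+$. Applied to $F(g)\bA\equiv x^g$, this gives the second claim. Applied to $\bA\equiv1$, it gives $x^b\bA\equiv x^b$, and the first claim follows from Proposition~\ref{Prop:F}.
\end{proof}

\subsection{Cluster monomials and triangular bases}

\begin{proof}[Proof of Theorem~\ref{Thm:Expansion}]
(a) The invariants on $\widehat\Gamma$ are mutable at $k$, because $\varphi(c)=c+[g_k]_+e_k$ belongs to the mutated basis. Their mutation is the extension of $\OS'$ attached to $g'=g+[g_k]_+e_k$. Theorem~\ref{Thm:Mutation} gives $\widehat\bA=\bE\bB$ and $\widehat\bA'=\bB\bE'$. Let $\bB_0$ and $\bB_1$ be the parts of $\bB$ of degree zero and one in $c$. By Proposition~\ref{Prop:F},
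\[
F(g)=\kappa\,\bE\,\bB_1\bB_0^{-1}\,\bE^{-1},\qquad F'(g')=\kappa\,\bB_1\bB_0^{-1}.
\]
The conjugation makes sense because $\bB_1\bB_0^{-1}$ has finitely many terms in each coset of $\bZ e_k$.

(b) Choose a mutation sequence from the initial seed to a seed containing the monomial, and mutate the invariants along it. In the last seed the monomial is $x^b$ with $b_i\ge0$ for $i\le n$, so it is a framed generating function by Lemma~\ref{Lemma:Product}. We go back one step at a time. The map $g\mapsto g+[g_k]_+e_k$ is bijective, so (a) and \eqref{Eqn:ClusterMutation} show that the expansion is a framed generating function in every seed of the sequence. In the initial seed it is thus equal to some $F(g)$. Since $F(g)$ is pointed at $g$, this vector is the $g$-vector.

(c) Write $g=b+h$ with $b=\sum_{i\le n}[g_i]_+f_i$. Then $h$ is the $g$-vector of a quantum cluster monomial of the injective seed. This monomial equals $L_h$, and by (b) it equals $F(h)$. Put $E_g=[x^bL_h]$. By Lemma~\ref{Lemma:Product} we have $E_g\bA\equiv x^g$.

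On the other hand, repeated use of Definition~\ref{Def:Triangular}, together with $\la f_i,\gamma\ra\ge0$ for $\gamma\in\Gamma^+$, gives
\[
E_g\in L_g+\sum_{\gamma\in\Gamma^+}q^{-1/2}\bZ[q^{-1/2}]\,L_{g+\gamma}.
\]
Inverting this unitriangular relation expresses $L_g-E_g$ as a possibly infinite combination of the $E_{g+\gamma}$ with coefficients in $q^{-1/2}\bZ[q^{-1/2}]$. Only finitely many of them contribute to any given monomial. Hence $L_g\bA\equiv x^g$, and $L_g=F(g)$ by Proposition~\ref{Prop:F}.
\end{proof}

\begin{rem}
Triangular bases are known to exist for acyclic quivers \cite{BZ2,KQ,Q1}, for quantum unipotent cells \cite{Q2} and for unpunctured surfaces \cite{QS}. In these cases Theorem~\ref{Thm:Expansion} shows that all $F(g)$ are finite sums and that they span an algebra. This is what is expected of the generating functions of line defects.
\end{rem}

\section{The Kronecker quantum cluster algebra}

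We use the principal quantization of \cite[Section 4]{CL}. Here $v=q^{-1/2}$, and the columns of $B$ are
\[
e_1=(0,-2,1,0),\qquad e_2=(2,0,0,1),\qquad\text{so that}\quad\la e_2,e_1\ra=2 .
\]
Put $g_n=(-n,n,0,0)$. The framed quiver of $g_n$ is the oriented triangle with $2$, $n$ and $n$ arrows, which is the framed quiver of the Wilson line $W_n$ in \cite{CN}. So $F(W_n)=F(g_n)$, formed with the trivial invariants.

Let $\qb Nk$ be the bar-invariant quantum binomial coefficient in $v$, with $\qb N0=1$ for all $N\in\bZ$. \c{C}anak\c{c}\i--Lampe define $s_n$ as a weighted sum over the perfect matchings of a snake graph with $2n$ tiles. They prove \cite[Section 4]{CL} that
\begin{equation}\label{Eqn:sn}
s_n=\sum_{0\le p\le a\le n}\qb ap\qb{n-p}{n-a}\,x^{g_n+ae_1+pe_2}.
\end{equation}
The quantum cluster variable $x_{-n}$ has $g$-vector $g_n-f_2$ and expansion
\begin{equation}\label{Eqn:xn}
x_{-n}=\sum_{a=0}^n\ \sum_{p=0}^{a+1}\qb{a+1}p\qb{n-p}{n-a}\,x^{g_n-f_2+ae_1+pe_2},
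\end{equation}
see Rupel \cite[Proposition 1.1]{Ru}. The passage to principal coefficients is by Tran \cite{T}.

\begin{theorem}\label{Thm:Kronecker}
For all $n\ge0$ we have $F(W_n)=s_n$. For all $n\ge1$ we have
\[
F(W_1)F(W_n)=F(W_{n+1})+M[0,0,1,1]\,F(W_{n-1}).
\]
\end{theorem}

\begin{proof}
The case $n=0$ is clear, so let $n\ge1$. Passing from $x_{-n}$ to $[x^{f_2}x_{-n}]$ multiplies the coefficient in \eqref{Eqn:xn} by $v^p$. The quantum Pascal rule gives
\[
v^p\qb{a+1}p=\qb ap+v^{a+1}\qb a{p-1}.
\]
The first summand yields \eqref{Eqn:sn}. The second contributes nothing for $a=0$. After the substitution $(a,p)=(a'+1,p'+1)$ it contributes $v^{2}v^{a'}$ times the coefficient of $x_{-(n-1)}$ at $(a',p')$. Hence
\[
s_n=[x^{f_2}x_{-n}]-v^2\,[x^{b}x_{-(n-1)}],\qquad b=(1,0,1,1).
\]
By Theorem~\ref{Thm:Expansion}(b), both quantum cluster variables are framed generating functions. Lemma~\ref{Lemma:Product} now gives $s_n\bA\equiv x^{g_n}$. Since $s_n$ is bar-invariant, $s_n=F(g_n)$ by Proposition~\ref{Prop:F}.

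For the product formula we compare the coefficients of $x^{g_{n+1}+ae_1+pe_2}$, using $s_1=x^{g_1}+x^{g_1+e_1}+x^{g_1+e_1+e_2}$. For $a=0$ and for $p=n+1$ both coefficients are $1$. Otherwise put $k=a-p$ and $N=n-p$. The identity to be checked is
\[
v^{-k}\qb ak\qb Nk+v^{N+1-a}\qb{a-1}{k-1}\qb N{k-1}+v^k\qb{a-1}k\qb{N+1}k=\qb ak\qb{N+1}k+\qb{a-1}k\qb Nk .
\]
It follows from the Pascal rules
\[
\qb ak=v^k\qb{a-1}k+v^{k-a}\qb{a-1}{k-1},\qquad\qb{N+1}k=v^{-k}\qb Nk+v^{N+1-k}\qb N{k-1}.\qedhere
\]
\end{proof}

\end{document}
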